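\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\calf}{\mathcal{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gt}{\Gamma^{\mathrm t}}

\title{Acylindrical hyperbolicity of outer automorphism groups of free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group which is a free product of at least three nontrivial groups. We show that $\Out(G)$ is acylindrically hyperbolic, with no assumption on the factors. This answers a question of Genevois and Horbez, and extends the theorem of Bestvina and Feighn on $\Out(\F_n)$.

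It follows that, for a finitely generated torsion-free group $G$ with infinitely many ends, $\Out(G)$ is acylindrically hyperbolic exactly when $G$ is $\F_2$ or a free product of three nontrivial groups. It also follows that closed orientable $3$-manifolds with at least three prime summands have acylindrically hyperbolic mapping class groups.
\end{abstract}

\tableofcontents

\section{Introduction}

Many groups which are far from being hyperbolic still have a nonelementary acylindrical action on a hyperbolic space. Such groups are called \emph{acylindrically hyperbolic} \cite{Osin}, and they share much of the algebraic richness of free groups. For instance, they are SQ-universal \cite{DGO}.

Automorphism groups are a major source of examples. Bestvina and Feighn proved that $\Out(\F_n)$ is acylindrically hyperbolic for $n\ge2$ \cite{BF10,BF14}. Genevois and Horbez proved the same for $\Aut(G)$, where $G$ is any finitely generated group with infinitely many ends \cite{GeH}. They noted that their theorem has no direct counterpart for $\Out(G)$, since $\Out(A*B)$ may be virtually a direct product of two infinite groups. They asked what happens for free products with at least three factors; see also \cite[Question~1]{Lyman}. We answer this question.

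\begin{thm}\label{thm:main}
Let $G$ be a finitely generated group which is a free product of three nontrivial groups. Then $\Out(G)$ is acylindrically hyperbolic.
\end{thm}

For torsion-free groups, this leads to a complete counterpart of the theorem of Genevois and Horbez.

\begin{cor}\label{cor:tf}
Let $G$ be a finitely generated torsion-free group with infinitely many ends. Then $\Out(G)$ is acylindrically hyperbolic if and only if $G\simeq\F_2$ or $G$ is a free product of three nontrivial groups.
\end{cor}

We prove Theorem~\ref{thm:main} for an arbitrary decomposition $G=G_1*\dots*G_p*\F_N$, in which the $G_i$ are nontrivial but may be freely decomposable. Let $\calf$ be the set of conjugacy classes of the $G_i$. We write $\Out(G,\calf)$ for the group of outer automorphisms which permute these classes. We write $\Out(G,\calf^{\mathrm t})$ for the normal subgroup of those which restrict on each $G_i$ to a conjugation by an element of $G$.

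\begin{thm}\label{thm:relative}
Assume that the $G_i$ are finitely generated and that $p+N\ge3$. Let $\mathcal A$ be a group with
$$\Out(G,\calf^{\mathrm t})\subseteq\mathcal A\subseteq\Out(G,\calf).$$
Then $\mathcal A$ is acylindrically hyperbolic, and some fully irreducible element of $\Out(G,\calf^{\mathrm t})$ is a generalised loxodromic element of $\mathcal A$.
\end{thm}

Let us compare this with earlier work. The group $\Out(G,\calf)$ acts on relative versions of the free splitting graph and of the free factor graph. These are hyperbolic by work of Handel and Mosher, Horbez, and Guirardel and Horbez \cite{HM1,Horbez,GuH}. The loxodromic isometries of the free factor graph are the fully irreducible automorphisms \cite{BF14,Gupta,GuH}. What was missing is a WPD element.

In $\Out(\F_n)$, every fully irreducible automorphism is WPD \cite{BF14}. For free products this is false: the stabiliser of the two fixed points at infinity of a fully irreducible automorphism need not be virtually cyclic \cite{GuH} (see also \cite{Syrigos}). The reason is that the trees in the relative outer space have infinite stabilisers, built from the arbitrary groups $G_i$ and $\Aut(G_i)$. A WPD element has to detect all of these automorphisms. Accordingly, Theorem~\ref{thm:main} fails without finite generation (Remark~\ref{rk:fg}).

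The remaining decompositions are easy to analyse, so we can treat all finitely generated free products.

\begin{thm}\label{thm:classification}
Let $G$ be a finitely generated group which is a nontrivial free product. Then $\Out(G)$ is acylindrically hyperbolic if and only if one of the following holds:
\begin{enumerate}
\item $G$ is a free product of three nontrivial groups;
\item $G\simeq\F_2$;
\item $G=A*B$, where $A$ and $B$ are freely indecomposable and not infinite cyclic, $\Aut(A)$ is acylindrically hyperbolic, and $\Aut(B)$ is finite.
\end{enumerate}
\end{thm}

Unlike the theorem of \cite{GeH}, our results do not cover the groups with infinitely many ends which only split over nontrivial finite subgroups. We leave that case open.

Here is a topological application.

\begin{cor}\label{cor:3mfd}
Let $M$ be a closed connected orientable $3$-manifold whose prime decomposition has at least three summands, none of which is $S^3$. Then $\pi_0(\mathrm{Diff}^+(M))$ is acylindrically hyperbolic.
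\end{cor}

\paragraph*{A word on the proof.}
It is enough to find one segment of the free factor graph which is almost fixed by only finitely many elements. We start with an arbitrary fully irreducible automorphism $g$, represented by a train track map $f:T\to T$. The paths $f^j(e)$, where $e$ is an edge, are called tiles.

The first ingredient is inspired by the \emph{persistence of long intersections} of \cite{GeH}. If two lines of $T$ share a tile $f^{2r}(e)$, then they share an edge in every free splitting at distance at most $r$ from $T$. This statement involves no compactness, so vertices of infinite valence do no harm. Together with a counting argument, it shows that the elements which almost fix a long segment of the axis of $g$ send a certain conjugacy class $[\alpha]$ into a finite set.

To control more than one conjugacy class, we bend the axis. Given a splitting $G=B*C$, we conjugate $C$ by a suitable long element of $B$. The axis in $T$ of the image of $\alpha$ then has long overlaps with its translates by a generating set of $B$. By persistence, the elements which almost fix the bent segment have finitely many restrictions to $B$, up to conjugacy. Two such bends suffice to control the whole of $G$.

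\paragraph*{Organization of the paper.}
Section~\ref{sec:prelim} collects background on splittings and train tracks. Section~\ref{sec:criterion} gives a criterion for the existence of a WPD element. In Section~\ref{sec:axis} we study the elements which almost fix a segment of the axis of a fully irreducible automorphism. Theorems~\ref{thm:main} and~\ref{thm:relative} are proved in Section~\ref{sec:three}, and the other statements in Section~\ref{sec:general}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Free splittings}

Fix a finitely generated group $G=G_1*\dots*G_p*\F_N$ with all $G_i$ nontrivial. Unless otherwise stated, we assume that
$$p\ge1\qquad\text{and}\qquad p+N\ge3.$$
We set $\Gamma=\Out(G,\calf)$ and $\Gt=\Out(G,\calf^{\mathrm t})$. An element or subgroup of $G$ is \emph{peripheral} if it is conjugate into some $G_i$. For a subgroup $R\subseteq G$, let $\Fix(R)\subseteq\Gamma$ be the group of outer automorphisms having a representative which is the identity on $R$.

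A \emph{splitting} is a minimal simplicial $G$-tree with no global fixed point, no inversions and trivial edge stabilisers, in which every $G_i$ is elliptic. We use the cell structure in which no vertex with trivial stabiliser has valence two. A splitting then has at most $E:=3(p+N)$ orbits of edges. A \emph{collapse} of $S$ is a splitting $S'$ obtained by collapsing orbits of edges, and $S$ is then a \emph{refinement} of $S'$.

A \emph{Grushko tree} is a splitting whose vertex stabilisers are peripheral. A \emph{proper free factor} is a nonperipheral vertex stabiliser of a splitting. An element of $\Gamma$ is \emph{fully irreducible} if no nonzero power of it preserves the conjugacy class of a proper free factor.

The group $\Gamma$ acts on splittings. If $\hat\varphi\in\Aut(G)$ represents $\varphi$, then $\varphi^{-1}S$ is the tree $S$ on which $\gamma$ acts as $\hat\varphi(\gamma)$. Thus $\alpha$ is elliptic in $S$ if and only if $\hat\varphi(\alpha)$ is elliptic in $\varphi S$.

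An equivariant piecewise linear map $u$ between Grushko trees has \emph{bounded backtracking}: there is $K$ such that $u([x,y])$ lies in the $K$-neighbourhood of $[u(x),u(y)]$ for all $x,y$ (see e.g.\ \cite[Section~5.2]{GeH}).

For a finite geodesic edge path $\sigma$ in a splitting, set
$$X(\sigma)=\{\gamma\in G\mid \sigma\text{ and }\gamma\sigma\text{ have a common edge}\}.$$
This set is finite, because edge stabilisers are trivial.

\subsection{Two hyperbolic graphs}

The vertices of the \emph{free splitting graph} $\FS$ are the splittings, up to equivariant homeomorphism. Two of them are adjacent if they have a common refinement. The \emph{free factor graph} $\FF$ is obtained from $\FS$ by joining any two splittings which have a common nonperipheral elliptic element.

\begin{thm}[\cite{HM1,Horbez}, {\cite[Section~2, Theorems~1 and~5]{GuH}}]\label{thm:background}
\leavevmode
\begin{enumerate}
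\item The graphs $\FS$ and $\FF$ are hyperbolic.
\item There is $K$ such that $d_\FF(x,z)+d_\FF(z,y)\le d_\FF(x,y)+K$ whenever $z$ lies on a geodesic of $\FS$ from $x$ to $y$.
\item An element of $\Gamma$ is loxodromic in $\FF$ if and only if it is fully irreducible.
\item A finitely generated subgroup of $\Gamma$ contains a fully irreducible element, or virtually preserves the conjugacy class of a proper free factor.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:existence}
The group $\Gt$ contains a fully irreducible element.
\end{lemma}

\begin{proof}
Since the $G_i$ are finitely generated, the Fouxe-Rabinovitch generators (see \cite{Gilbert}) show that $\Gt$ is finitely generated. So it suffices to check that the conjugacy class of a proper free factor $A$ has an infinite orbit.

Write $G=A_1*A_2*B$ relative to $\calf$, where $A=A_1*A_2$ and $A_2$ is a single factor of the Kurosh decomposition of $A$. If $A_1\neq1$, let $w=ab$ with $a\in A_1$ and $b\in B$ nontrivial, and conjugate $A_2$ by $w^m$. If $A_1=1$, then $A_2=\langle x\rangle$ and $B$ contains a nonperipheral element $w$; send $x$ to $xw^m$. In both cases the images of $A$ have minimal subtrees, in a fixed Grushko tree, whose number of orbits of edges tends to infinity with $m$.
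\end{proof}

The next lemma is a relative version of a standard estimate; compare \cite[Section~3]{BF14}.

\begin{lemma}\label{lem:short}
Let $U$ be a Grushko tree, and let $\alpha$ be a nonperipheral element whose axis in $U$ has $L$ edges per period. If $\alpha$ is elliptic in a splitting $S$, then $d_\FF(S,U)\le3L+5$.
\end{lemma}

\begin{proof}
Refine $S$ by replacing each vertex with nonperipheral stabiliser by the minimal subtree of this stabiliser in $U$. After subdividing, we get a tree $U_0$ and an equivariant simplicial map $U_0\to U$, which may collapse edges. This map is injective on the axis of $\alpha$, and the axis misses an orbit of edges of $U_0$.

We factor the map as $U_0\to U_1\to\cdots$. If $U_i\to U$ collapses an edge, we collapse its orbit. Otherwise, if the map is not injective, we fold two adjacent edges with the same image. They lie in distinct orbits, since $U$ has trivial edge stabilisers. After each move we pass to the minimal subtree. Each move decreases the number of orbits of edges and has length at most $3$ in $\FS$. The sequence ends with $U$, and the axis of $\alpha$ has $L$ edges per period throughout.

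If the axis misses an orbit of edges of $U_i$, then $\alpha$ is elliptic in a collapse of $U_i$, so $d_\FF(S,U_i)\le2$. Take the last such $i$. Either $U_i=U$, or $U_{i+1}$ has at most $L$ orbits of edges and at most $L$ further moves remain.
\end{proof}

\subsection{Train tracks}

Let $g\in\Gamma$ be fully irreducible. By \cite[Section~8]{FM} (see also \cite{HM3}), it has a \emph{train track representative}. This consists of a representative $\Phi\in\Aut(G)$, a Grushko tree $T$ and a map $f:T\to T$ with the following properties:
\begin{itemize}
\item $f(\gamma x)=\Phi(\gamma)f(x)$ for all $\gamma\in G$ and $x\in T$;
\item $f$ sends vertices to vertices, and all its iterates are injective on edges;
\item some power of the transition matrix of $f$ is positive.
\end{itemize}
A \emph{$j$-tile} is a path $f^j(e)$, where $e$ is an edge. For each $j$ there are finitely many orbits of $j$-tiles.

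The subgroups $\langle X(\sigma)\rangle$ are closely related to the filling paths of Handel and Mosher \cite{HM3}, who prove much more precise statements than the following one.

\begin{lemma}\label{lem:normalise}
After replacing $g$ by a positive power, we may assume that for every edge $e$:
\begin{enumerate}
\item $f(e)$ crosses every orbit of edges at least three times;
\item $\langle X(f(e))\rangle$ is not elliptic in any splitting.
\end{enumerate}
\end{lemma}

\begin{proof}
The first property holds for all large powers, so assume it. After changing $\Phi$ by an inner automorphism, there is an edge $e_0\subseteq f(e_0)$. The path $f(e_0)$ crosses some orbit twice in the same direction, so $X(f(e_0))$ contains a nonperipheral element $\gamma$. Then $X(f^{m+1}(e_0))$ contains $\gamma$ and $\Phi^m(\gamma)$.

If both are elliptic in a splitting $S$, then $d_\FF(S,g^mS)\le1$. For large $m$ this is impossible, since $g$ has positive stable translation length in $\FF$. Every $(m+2)$-tile contains a translate of $f^{m+1}(e_0)$, so $g^{m+2}$ is as required.
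\end{proof}

\emph{From now on we fix a fully irreducible $g\in\Gt$ and $(\Phi,T,f)$ as in Lemma~\ref{lem:normalise}. We set $T_i=g^{-i}T$.} Every tree in the orbit $\Gamma\cdot T$ has the same underlying tree as $T$, so we may speak of its tiles.

\begin{lemma}\label{lem:transfer}
For every $\rho$ there are $r,c$ with the following property. If $\varphi\in\Gamma$ moves $T_a$ and $T_b$ by at most $\rho$ in $\FF$, then it moves $T_i$ by at most $r$ in $\FS$ whenever $a+c\le i\le b-c$.
\end{lemma}

\begin{proof}
The sequence $(T_i)$ is a quasigeodesic in $\FF$, hence also in $\FS$. Consider a geodesic quadrilateral of $\FS$ with vertices $T_a,T_b,\varphi T_b,\varphi T_a$. By Theorem~\ref{thm:background}(2), the sides $[T_a,\varphi T_a]$ and $[T_b,\varphi T_b]$ stay within $\FF$-distance $\rho+K$ of $T_a$ and $T_b$ respectively. If $c$ is large, then $T_i$ is far from these sides, so it is at bounded $\FS$-distance from some $\varphi T_{i'}$.

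By hyperbolicity of $\FF$, the distance $d_\FF(T_i,\varphi T_i)$ is bounded in terms of $\rho$. Hence so are $d_\FF(T_i,T_{i'})$ and $|i-i'|$, and the lemma follows.
\end{proof}

Give $T$ the Perron--Frobenius metric, so that $f$ stretches every edge by the same factor $\lambda$. As $T$ has at least two orbits of edges, $\lambda\ge6$. Scale the metric so that $f$ has backtracking at most $1$. Then $f^k$ has backtracking at most $\lambda^k$. Let $\varepsilon$ be the smallest length of an edge.

A path is \emph{legal} if all iterates of $f$ are injective on it. A geodesic is cut into maximal legal subpaths by its \emph{illegal turns}. We call a legal path \emph{long} if its length is at least $5$. For a geodesic $\sigma$, possibly infinite, let $\gap(\sigma)$ be the supremum of the lengths of the subpaths of $\sigma$ which contain no long legal path. Since $T$ is a tree,
\begin{equation}\label{eq:subadd}
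\gap([x,z])\le\gap([x,y])+\gap([y,z]).
\end{equation}
The following is a form of the critical constant argument of \cite{BFH}.

\begin{lemma}\label{lem:pieces}
Let $[x,y]=\sigma_1\cdots\sigma_n$ be a subdivision into legal paths, and let $k\ge1$. Then $[f^kx,f^ky]=\sigma_1'\cdots\sigma_n'$, where each $\sigma_i'$ is trivial or a subpath of $f^k(\sigma_i)$. If $\sigma_i$ has length more than $4$, then $\sigma_i'$ contains the image of the part of $\sigma_i$ at distance at least $2$ from its endpoints.

If $x$ and $y$ are vertices, then
\begin{equation}\label{eq:iterate}
\gap([f^kx,f^ky])\le5\big(\gap([x,y])/\varepsilon+2\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\sigma_i=[x_{i-1},x_i]$. Identify $[f^kx,f^ky]$ with a real interval, and let $t_i$ be the projection of $f^kx_i$ to it. Put $\sigma_i'=[\max_{l<i}t_l,\max_{l\le i}t_l]$. If this path is nontrivial, it lies in $[t_{i-1},t_i]\subseteq f^k(\sigma_i)$.

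Bounded backtracking gives $d(f^kx_i,t_i)\le\lambda^k$. Applied to $[x,x_i]$, it also gives $t_l\le t_i+\lambda^k$ for $l\le i$. If $\sigma_i$ has length more than $4$, it follows that $t_i>t_{i-1}+2\lambda^k$ and that $\sigma_i'\supseteq[t_{i-1}+\lambda^k,t_i]$. This proves the first part.

Now let the $\sigma_i$ be the maximal legal subpaths. If $\sigma_i$ is long, so is $\sigma_i'$. At most $\gap([x,y])/\varepsilon$ consecutive paths $\sigma_i$ fail to be long. So a subpath of $[f^kx,f^ky]$ containing no long legal path overlaps at most $\gap([x,y])/\varepsilon+2$ of the $\sigma_i'$, each in length less than $5$.
\end{proof}

We also use this lemma for the axis of an element $\alpha$, by applying it to the segments $[\alpha^{-m}x,\alpha^mx]$ with $m\to\infty$. In particular, the number of illegal turns per period does not increase when $\alpha$ is replaced by $\Phi(\alpha)$.

\section{A general criterion for acylindrical hyperbolicity}\label{sec:criterion}

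In this section, $\Gamma$ is any group acting on a $\delta$-hyperbolic graph $Z$ with a basepoint $o$. For $x,y\in Z$, set
$$Q_\rho(x,y)=\{\varphi\in\Gamma\mid d(x,\varphi x)\le\rho\text{ and }d(y,\varphi y)\le\rho\}.$$
A loxodromic element $h$ is \emph{WPD} if for every $r$ there is $m$ such that $Q_r(h^{-m}o,h^mo)$ is finite. In that case, every subgroup which contains $h$ and is not virtually cyclic is acylindrically hyperbolic. Moreover $h$ is a \emph{generalised loxodromic element} of it, that is, $h$ is loxodromic for some acylindrical action on a hyperbolic space \cite[Theorems~1.2 and~1.4]{Osin}.

A subgroup $\Lambda\subseteq\Gamma$ is \emph{of general type} if it contains a loxodromic element and has no orbit of cardinality at most two in $\partial Z$. The pairs of fixed points $(h^-,h^+)$ of its loxodromic elements are then dense in the square of its limit set \cite[8.2.G]{Gromov}.

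It is well known that the WPD property can be tested with a single value of $r$; compare \cite[Proposition~5.31]{DGO}. We need a version with two segments.

\begin{prop}\label{prop:criterion}
Let $\Lambda\subseteq\Gamma$ be of general type. There is $\rho$ with the following property. Assume that $x_1,y_1,x_2,y_2\in\Lambda\cdot o$ are such that
$$Q_\rho(x_1,y_1)\cap\psi\,Q_\rho(x_2,y_2)\,\psi^{-1}$$
is finite for every $\psi\in\Lambda$. Then $\Lambda$ contains an element which is WPD for the action of $\Gamma$.
\end{prop}

\begin{proof}
In this proof, \emph{bounded} means bounded in terms of $\delta$, $\Lambda$ and $o$. An \emph{axis} of a loxodromic element is a $(1,20\delta)$-quasigeodesic joining its fixed points.

Any two points $x,y\in\Lambda\cdot o$ are at bounded distance from an axis of an element of $\Lambda$. This is clear if $d(x,y)$ is bounded. Otherwise, fix two distinct limit points $\zeta,\zeta'$ of $\Lambda$, and write $y=\psi o$. One of $\psi\zeta,\psi\zeta'$ has bounded Gromov product with $x$ at $y$. Arguing in the same way at $x$, we find two limit points joined by a line which passes at bounded distance from $x$ and $y$. We then approximate them by a pair of fixed points.

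Let $h_1,h_2\in\Lambda$ be obtained in this way from $(x_1,y_1)$ and $(x_2,y_2)$. After possibly inverting $h_2$, we have $h_1^-\ne h_2^+$. For large $n$, the points $h_1^{-n}x_1,h_1^{-n}y_1,h_2^nx_2,h_2^ny_2$ are at bounded distance from a line joining $h_1^-$ to $h_2^+$. Approximate this pair by a pair of fixed points, and conjugate by $h_1^n$. We obtain a loxodromic $h\in\Lambda$ and $\psi=h_1^nh_2^n$ such that, for all large $m$, the four points $x_1,y_1,\psi x_2,\psi y_2$ are within a bounded distance $c$ of a geodesic $I_m=[h^{-m}o,h^mo]$.

Fix $r$, and take $m$ large. By thinness of quadrilaterals, each $\varphi\in Q_r(h^{-m}o,h^mo)$ acts on the part of $I_m$ near these four points as a translation by some $t(\varphi)$, up to an error $\kappa=\kappa(\delta)$. Moreover $|t(\varphi)|\le r+\kappa$. If $|t(\varphi)-t(\varphi')|\le1$, then $\varphi^{-1}\varphi'$ moves each of the four points by at most $\rho:=2\kappa+2c+1$. By assumption, this leaves finitely many possibilities for $\varphi^{-1}\varphi'$. Hence $Q_r(h^{-m}o,h^mo)$ is finite.
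\end{proof}

In the rest of the paper, $Q_\rho$ refers to the action of $\Gamma=\Out(G,\calf)$ on $\FF$.

\section{Fully irreducible automorphisms}\label{sec:axis}

The goal of this section is Proposition~\ref{prop:class}. It says that the elements which almost fix a long segment of $(T_i)$ send some nonperipheral conjugacy class into a finite set.

\subsection{Persistence of long intersections}

Let $\Omega$ be the set of all conjugates of the $G_i$. It is nonempty because $p\ge1$. Each element of $\Omega$ fixes exactly one vertex in a splitting $S$, which defines an equivariant map $\pi_S:\Omega\to S$. By minimality, its image meets both sides of every edge.

\begin{de}
Let $\sigma=e_1\cdots e_n$ be a geodesic edge path in a Grushko tree $U$. Let $\sigma^-\subseteq\Omega$ be the set of points which $\pi_U$ sends to the initial side of $e_1$. Let $\sigma^+$ be the set of those sent to the terminal side of $e_n$. We say that $\sigma$ \emph{forces} an edge of a splitting $S$ if this edge separates $\pi_S(\sigma^-)$ from $\pi_S(\sigma^+)$. We write $J_S(\sigma)$ for the union of the forced edges.
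\end{de}

If $J_S(\sigma)$ is nonempty, it is a segment, namely the bridge between the convex hulls of $\pi_S(\sigma^-)$ and $\pi_S(\sigma^+)$. Clearly $J_S(\gamma\sigma)=\gamma J_S(\sigma)$, and $\sigma\subseteq\sigma'$ implies $J_S(\sigma)\subseteq J_S(\sigma')$.

\begin{lemma}\label{lem:forcing}
\leavevmode
\begin{enumerate}
\item If $\sigma$ lies on the axis of $\alpha$ in $U$ and forces an edge of $S$, then $\alpha$ is loxodromic in $S$ and its axis contains $J_S(\sigma)$.
\item If $\sigma_1,\sigma_2$ lie on a geodesic of $U$ and have no common edge, then $J_S(\sigma_1)$ and $J_S(\sigma_2)$ have no common edge.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $s$ be a forced edge, let $P\in\Omega$, and let $x$ be any vertex of $S$. For large $m$, the edge $s$ separates $\alpha^{-m}\pi_S(P)$ from $\alpha^m\pi_S(P)$. Since edge stabilisers are trivial, $s$ lies in only finitely many translates of $[x,\pi_S(P)]$. So $s$ separates $\alpha^{-m}x$ from $\alpha^mx$ for large $m$. As $x$ is arbitrary, the claim follows.

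(2) Say that $\sigma_1$ comes first. Since $\sigma_2^+\subseteq\sigma_1^+$, an edge forced by both paths would separate $\pi_S(\sigma_1^+)$ from $\pi_S(\sigma_2^-)$. But the terminal vertex of $\sigma_1$ has nontrivial stabiliser or valence at least three, so $\sigma_1^+\cap\sigma_2^-\neq\emptyset$.
\end{proof}

\begin{prop}\label{prop:persistence}
Let $U\in\Gamma\cdot T$, let $r$ be an integer, and let $S$ be a splitting with $d_\FS(U,S)\le r$. Then every $2r$-tile of $U$ forces an edge of $S$.
\end{prop}

\begin{proof}
We may assume that $U=T$. We show by induction on $j$ that, if $S$ is obtained from $T$ by $j$ refinements and collapses, then every $j$-tile forces an edge of $S$. For $j=0$, each edge forces itself.

Assume the statement for $S$ and $j$. Let $\sigma=f^{j+1}(e)$ and $J=J_S(\sigma)$. As $\sigma$ contains a $j$-tile, $J$ is nonempty. If $S'$ refines $S$, then $\sigma$ forces the edges of $S'$ which correspond to those of $J$.

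Suppose that $S'$ is a collapse of $S$ and that $\sigma$ forces no edge of $S'$. Then $J$ is collapsed to a vertex $v$. For every $\gamma\in X(f(e))$, the paths $\sigma$ and $\Phi^j(\gamma)\sigma$ share a $j$-tile. So $J$ and $\Phi^j(\gamma)J$ share an edge, and $\Phi^j(\gamma)$ fixes $v$. Thus $\langle X(f(e))\rangle$ is elliptic in $g^{-j}S'$, contrary to Lemma~\ref{lem:normalise}.
\end{proof}

Recall that $\varphi^{-1}U$ is the tree $U$ with the action precomposed by $\hat\varphi$. So $J_{\varphi^{-1}U}(\sigma)$ can be viewed as a path in $U$.

\begin{cor}\label{cor:returns}
Let $U\in\Gamma\cdot T$, and let $\varphi\in\Gamma$ move $U$ by at most $r$ in $\FS$. Let $\sigma$ be a geodesic edge path in $U$, and view $J=J_{\varphi^{-1}U}(\sigma)$ as a path in $U$. If $\sigma\cap\gamma\sigma$ contains a $2r$-tile, then $\hat\varphi(\gamma)\in X(J)$.
\end{cor}

\begin{proof}
An edge forced by this tile lies in both $J$ and $\hat\varphi(\gamma)J$.
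\end{proof}

\subsection{Density of tiles}

Let $\mathcal E(r)$ be the set of nonperipheral elements of $G$ which are elliptic in some splitting at $\FS$-distance at most $r$ from $T$. We show that, under iteration of $\Phi$, their axes become almost covered by tiles at a uniform rate. For free groups, estimates of this kind go back to \cite{BFH,BF14}.

\begin{lemma}\label{lem:gaps}
For every $r$ there are $k,L$ such that, for every $\alpha\in\mathcal E(r)$, the axis of $\Phi^k(\alpha)$ in $T$ has gap at most $L$.
\end{lemma}

\begin{proof}
Call a splitting $S$ \emph{$(k,L)$-good} if there is a map $q$ from the edges of $S$ to the vertices of $T$ such that $q(\gamma s)=\Phi^k(\gamma)q(s)$, and such that
$$\gap([q(s),q(s')])\le L\quad\text{whenever $s$ and $s'$ share a vertex.}$$
Suppose that $\alpha$ fixes a vertex of such a splitting, and let $s$ be an edge at this vertex. Then all the segments $[q(s),\Phi^k(\alpha)^mq(s)]$ have gap at most $L$, and so does the axis of $\Phi^k(\alpha)$.

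It therefore suffices to prove, by induction on $j$, that there are $k,L$ such that every splitting obtained from $T$ by $j$ refinements and collapses is $(k,L)$-good. For $T$ itself, send each edge equivariantly to one of its endpoints.

Let $S$ be $(k_0,L_0)$-good. By \eqref{eq:iterate}, composing with $f^{k-k_0}$ shows that $S$ is $(k,L')$-good for every $k\ge k_0$, where $L'$ depends only on $L_0$. Let $q$ be the corresponding map. We will choose $k$ below.

\medskip\noindent\textbf{Refinements.} Let $S'$ refine $S$. We keep the value of $q$ on the edges which come from $S$. To a new edge lying over a vertex $v$ of $S$ we assign, equivariantly, the value of $q$ on some edge at $v$. This shows that $S'$ is $(k,L')$-good.

\medskip\noindent\textbf{Collapses.} Let $S'$ be a collapse of $S$, and restrict $q$ to its edges. Let $v$ be a vertex of $S'$, with stabiliser $A$. Let $\mathcal S$ be the set of edges of $S$ which meet the preimage of $v$. We must bound $\gap([q(s),q(s')])$ for $s,s'\in\mathcal S$.

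The adjacency graph on $\mathcal S$ is connected, and has at most $2E$ orbits of vertices under $A$. Fix $s_0\in\mathcal S$. Every element of $\mathcal S$ is within $2E$ steps of $A\cdot s_0$, and $A$ is generated by the elements $a$ such that $as_0$ is within $4E+1$ steps of $s_0$. Put $x=q(s_0)$ and $L_1=(4E+1)L'$. By \eqref{eq:subadd}, these generators satisfy $\gap([x,\Phi^k(a)x])\le L_1$.

Let $A'=\Phi^k(A)$, and let $H\subseteq T$ be the convex hull of $A'x$. Cut $H$ into \emph{arcs} at its branch points, at the points of $A'x$, and at the points with nontrivial stabiliser in $A'$. The group $A'$ has Kurosh rank at most $p+N$, so there are at most $E$ orbits of arcs under $A'$. The $A'$-translates of the segments $[x,\Phi^k(a)x]$ cover $H$, and each of them is a union of arcs. So every arc has gap at most $L_1$.

We claim that, if $k$ is large in terms of $j$ and $L_0$, then every segment of $H$ has gap at most $L_2:=(2E+2)L_1$. Otherwise, some segment of length more than $L_2$ contains no long legal path. It meets each arc in length at most $L_1$, so it contains $2E+1$ consecutive arcs. Two of these are in the same orbit with the same orientation. Hence $A'$ contains a loxodromic element of translation length at most $2EL_1$ in $T$. Its preimage under $\Phi^k$ is elliptic in $S'$, and has at most $2EL_1/\varepsilon$ edges per period in $T_k$. By Lemma~\ref{lem:short},
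$$d_\FF(T,T_k)\le d_\FF(T,S')+d_\FF(S',T_k)\le(j+1)+6EL_1/\varepsilon+5.$$
This fails for large $k$, because $g$ is loxodromic and $L_1$ does not depend on $k$. The claim follows.

By \eqref{eq:subadd}, we conclude that $\gap([q(s),q(s')])\le2L_1+L_2$ for all $s,s'\in\mathcal S$.
\end{proof}

\begin{lemma}\label{lem:density}
For all $r,j$ and $\eta>0$, there is $m_0$ with the following property. Let $\alpha\in\mathcal E(r)$ and $m\ge m_0$. Then the axis of $\Phi^m(\alpha)$ in $T$ contains a $\Phi^m(\alpha)$-invariant family of $j$-tiles, with no common edges, which covers a proportion at least $1-\eta$ of its edges.
\end{lemma}

\begin{proof}
Let $k,L$ be given by Lemma~\ref{lem:gaps}, and write $\|\cdot\|$ for translation length in $T$. Every subpath of length $L+1$ of the axis of $\Phi^k(\alpha)$ contains a long legal path. By Lemma~\ref{lem:pieces},
$$\|\Phi^{k+n}(\alpha)\|\ge\frac{\lambda^n}{L+1}\,\|\Phi^k(\alpha)\|.$$
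On the other hand, the axis of $\Phi^{k+n}(\alpha)$ has at most $\|\Phi^k(\alpha)\|/\varepsilon$ illegal turns per period. So the number of illegal turns per unit length tends to $0$ with $n$, uniformly in $\alpha$.

Now take the edges of the axis of $\Phi^{m-j}(\alpha)$ which are at distance at least $2$ from all illegal turns. By Lemma~\ref{lem:pieces}, their images under $f^j$ lie on the axis of $\Phi^m(\alpha)$ and have no common edges. Since $\|\Phi^m(\alpha)\|\le\lambda^j\|\Phi^{m-j}(\alpha)\|$, the proportion which they leave uncovered tends uniformly to $0$.
\end{proof}

\subsection{Controlling a conjugacy class}

\begin{prop}\label{prop:class}
For every integer $r$, there are a nonperipheral element $\alpha_0\in G$ and an integer $m\ge0$ such that the set of conjugacy classes
$$\{\varphi[\alpha_0]\mid\varphi\in\Gamma\text{ moves }T_0\text{ and }T_{-m}\text{ by at most }r\text{ in }\FS\}$$
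is finite.
\end{prop}

\begin{proof}
Choose an edge $e$ and a nonperipheral $\gamma\in X(f(e))$. Put
$$\sigma_0=f^{2r+1}(e),\qquad\alpha_0=\Phi^{2r}(\gamma).$$
Then $\sigma_0\cap\alpha_0\sigma_0$ contains a $2r$-tile, and every $(2r+2)$-tile contains a translate of $\sigma_0$. Choose $c>0$ such that all $(2r+2)$-tiles have at most $1/(2c)$ edges. Then choose $j$ such that all $j$-tiles have at least $4/c^2$ edges.

Fix $r_0$ and an element $\beta\in\mathcal E(r_0)$, and put $\beta_m=\Phi^m(\beta)$. Let $\varphi$ be as in the statement. Since $\varphi$ moves $T_{-m}=g^mT$ by at most $r$, we have $\Phi^{-m}\hat\varphi(\beta_m)\in\mathcal E(r+r_0)$. So Lemma~\ref{lem:density} applies both to the axis $\ell$ of $\beta_m$ in $T$ and to its axis $\ell'$ in $\varphi^{-1}T$. Let $n$ and $n'$ be the numbers of edges per period of $\ell$ and $\ell'$. We can fix $m$, independently of $\varphi$, so that the following hold.
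\begin{enumerate}
\item[(a)] Each of $\ell,\ell'$ contains a periodic family of translates of $\sigma_0$ with no common edges. These families have at least $cn$ and $cn'$ members per period, respectively.
\item[(b)] The line $\ell'$ contains a periodic family of $j$-tiles with no common edges, which leaves at most $c^2n'/4$ edges per period uncovered.
\end{enumerate}

By Proposition~\ref{prop:persistence} and Lemma~\ref{lem:forcing}, the paths of (a) in $\ell'$ force pairwise distinct edges of $\ell$. Hence $n\ge cn'$. In the same way, the paths of (a) in $\ell$ force nonempty segments of $\ell'$ with no common edges. There are at least $cn\ge c^2n'$ of these segments per period.

If such a segment is not contained in a tile of (b), then it contains an uncovered edge or the last edge of one of these tiles. There are at most $c^2n'/2$ such edges per period. Therefore, for some $w\in G$, the segment $J_{\varphi^{-1}T}(w\sigma_0)$ is contained in a $j$-tile $\tau$.

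By Corollary~\ref{cor:returns}, we have $\hat\varphi(w\alpha_0w^{-1})\in X(\tau)$. There are finitely many orbits of $j$-tiles and each $X(\tau)$ is finite, so there are finitely many possibilities for $\varphi[\alpha_0]$.
\end{proof}

\section{Free products with at least three factors}\label{sec:three}

\subsection{Twists}

In this subsection and the next, fix a decomposition $G=B*C$ in which every $G_i$ is conjugate into $B$ or $C$. We assume that $C\ne1$, and that $B$ is neither peripheral nor virtually cyclic. Let $S$ be the Bass--Serre tree.

For $\gamma\in B$, the \emph{twist} $D_\gamma$ is the automorphism which is the identity on $B$ and sends $c\in C$ to $\gamma c\gamma^{-1}$. We use the same notation for its outer class. The twists form a subgroup of $\Gt$ which fixes $S$.

In a Grushko tree, the stabiliser of an endpoint of an axis is cyclic. So the endpoints of the axes of elements of $B$ have infinite $B$-orbits. Also, a nontrivial element of $G$ fixes at most two ends.

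\begin{lemma}\label{lem:word}
Let $U$ be a Grushko tree, and let $\tau$ be a nontrivial edge path on the axis of a nonperipheral element $\beta\in B$. Then there are a segment $\omega$ on the axis of an element of $B$, and generators $b_1,\dots,b_n$ of $B$, such that $\omega$ contains $\tau,b_1\tau,\dots,b_n\tau$.
\end{lemma}

\begin{proof}
Orient $\tau$ from the repelling end $\beta^-$ to the attracting end $\beta^+$. Let $\mathcal U$ be the set of $u\in B$ such that some geodesic crosses first $\tau$ and then $u\tau$, both positively. It contains $\beta^m$ for large $m$.

Let $s\in B$. If $s\beta^+\neq\beta^-$, then for large $m$ the line from $\beta^-$ to $s\beta^+$ crosses $\beta^{-m}\tau$ and then $s\beta^m\tau$, both positively. So $\beta^ms\beta^m\in\mathcal U$, and $s\in\langle\mathcal U\rangle$. If $s\beta^+=\beta^-$, choose $t\in B$ with $t\beta^+\notin\{\beta^-,\beta^+\}$. The previous case applies to $t$ and $st$, so again $s\in\langle\mathcal U\rangle$.

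As $B$ is finitely generated, it is generated by some $u_1,\dots,u_n\in\mathcal U$. Put $b_i=u_1\cdots u_i$. One geodesic segment $\omega$ crosses $\tau,b_1\tau,\dots,b_n\tau$ positively and in this order, beginning with $\tau$ and ending with $b_n\tau$. It lies on the axis of $b_n$.
\end{proof}

\begin{lemma}\label{lem:twist}
Let $U$ be a Grushko tree, and let $\omega$ be a segment on the axis in $U$ of an element $u\in B$. Let $Y\subseteq G$ be a finite set of elements which are loxodromic in $S$. Then there is a twist $D$ such that, for every $\alpha\in Y$, the axis of $D(\alpha)$ in $U$ contains a translate of $\omega$. Moreover, each class $[\alpha]$ with $\alpha\in Y$ has infinitely many images under twists.
\end{lemma}

\begin{proof}
Refine $S$ to a Grushko tree $\hat S$ in which the vertex fixed by $B$ is replaced by the minimal subtree $U_B$ of $B$ in $U$. Let $x\in U_B$ be the point where the edge leading to $C$ is attached. Choose an equivariant piecewise linear map $\hat S\to U$ which is the identity on $U_B$.

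Each $\alpha\in Y$ is conjugate to a product $a_1c_1\cdots a_lc_l$, with $a_i\in B$ and $c_i\in C$ nontrivial. Then $D_\gamma(\alpha)$ is conjugate to the product obtained by replacing each $a_i$ with $\gamma^{-1}a_i\gamma$. So a period of its axis in $\hat S$ contains a translate of $[\gamma x,a_1\gamma x]$.

Choose $t\in B$ such that the end $tu^+$ is fixed by none of the finitely many elements $a_1$, and let $\gamma=tu^m$. As $m\to\infty$, the segments $[\gamma x,a_1\gamma x]$ contain longer and longer parts of the axis of $tut^{-1}$. In particular, the translation length of $D_\gamma(\alpha)$ in $\hat S$ tends to infinity. By bounded backtracking, the axis of $D_\gamma(\alpha)$ in $U$ contains a translate of all but a bounded part of this segment. For large $m$ it contains a translate of $\omega$.
\end{proof}

We will use the following observation twice. If $\alpha$ is nonperipheral, then
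\begin{equation}\label{eq:lox}
\Phi^M(\alpha)\text{ is loxodromic in }S\text{ for all but finitely many }M\in\Z.
\end{equation}
Indeed, the splittings $g^{-M}S$ in which $\alpha$ is elliptic form a set of diameter at most $1$ in $\FF$.

\begin{lemma}\label{lem:general}
The action of $\Gt$ on $\FF$ is of general type.
\end{lemma}

\begin{proof}
An orbit of cardinality at most two in $\partial\FF$ would consist of fixed points of $g$. A subgroup $H$ of index at most two in the group of twists would then fix the limit of $T_{\pm i}$ as $i\to+\infty$, for some choice of sign. As $H$ also fixes $S$, its elements move all the $T_{\pm i}$ with $i\ge0$ by a uniformly bounded amount in $\FF$. By Lemma~\ref{lem:transfer}, there is $r$ such that they move $T_{\pm i}$ by at most $r$ in $\FS$ for all large $i$.

Let $\alpha_0$ be given by Proposition~\ref{prop:class} for this $r$. Conjugating by $g^{\mp M}$, we see that $g^{\mp M}[\alpha_0]$ has a finite $H$-orbit for all large $M$. This contradicts \eqref{eq:lox} and Lemma~\ref{lem:twist}.
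\end{proof}

\subsection{Controlling a free factor}

\begin{prop}\label{prop:factor}
For every $\rho$, there are $x,y\in\Gt\cdot T$ and an element $\alpha\in G$, loxodromic in $S$, such that $Q_\rho(x,y)$ is covered by finitely many left cosets of $\Fix(\langle B,\alpha\rangle)$.
\end{prop}

\begin{proof}
\textbf{Bending the axis.} Let $M\ge0$ and let $D$ be a twist. Both will be chosen later. Since $(T_i)$ is a quasigeodesic in $\FF$ and $D$ fixes $S$, the Gromov product $(DT_{2M}\mid DT_{-2M})_S$ is bounded independently of $M$ and $D$. By hyperbolicity, so is $(T_{2M}\mid DT_{\pm2M})_S$ for at least one sign. We fix such a sign, which depends on $M$ and $D$, and put
$$x=T_{2M},\qquad y=DT_{\pm2M}.$$

The points $T_i$ and $DT_{\pm i}$ with $0\le i\le2M$ are uniformly close to a geodesic $[x,y]$ of $\FF$. So their displacements under $Q_\rho(x,y)$ are bounded independently of $M$ and $D$. Apply Lemma~\ref{lem:transfer} to $\varphi$ and to $D^{-1}\varphi D$. We get integers $r,c$, \emph{independent of $M$ and $D$}, such that every $\varphi\in Q_\rho(x,y)$ satisfies
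\begin{equation}\label{eq:displ}
d_\FS(T_i,\varphi T_i)\le r\quad\text{and}\quad d_\FS(DT_{\pm i},\varphi DT_{\pm i})\le r\qquad(c\le i\le2M-c).
\end{equation}

\medskip\noindent\textbf{Choice of $M$.} Let $\alpha_0$ and $m$ be given by Proposition~\ref{prop:class} for this $r$. Fix a nonperipheral element $\beta\in B$. By \eqref{eq:lox} and Lemma~\ref{lem:density}, we can choose $M\ge m+c$ such that:
\begin{itemize}
\item both $\alpha_+=\Phi^{-M}(\alpha_0)$ and $\alpha_-=\Phi^M(\alpha_0)$ are loxodromic in $S$;
\item the axis of $\beta$ in $U:=T_M$ contains a $2r$-tile $\tau$.
\end{itemize}

\medskip\noindent\textbf{Choice of $D$.} Let $\omega$ and $b_1,\dots,b_n$ be given by Lemma~\ref{lem:word} for $\tau$. By Lemma~\ref{lem:twist}, we can choose $D$ such that the axes in $U$ of both $D(\alpha_+)$ and $D(\alpha_-)$ contain a translate of $\omega$. The sign and the points $x,y$ are now determined. Let $\alpha$ be a conjugate of $D(\alpha_\pm)$ whose axis in $U$ contains $\omega$. It is loxodromic in $S$, because $D$ fixes $S$.

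\medskip\noindent\textbf{Counting.} Put $\psi=Dg^{\mp M}$. Then $\psi[\alpha_0]=[\alpha]$, and $\psi$ sends $T_0$ and $T_{-m}$ to $DT_{\pm M}$ and $DT_{\pm M-m}$. By \eqref{eq:displ}, Proposition~\ref{prop:class} applies to $\psi^{-1}\varphi\psi$ for every $\varphi\in Q_\rho(x,y)$. Hence $\varphi[\alpha]$ takes finitely many values.

Let $\sigma$ be an edge path on the axis of $\alpha$ in $U$ which contains $\omega$ and $\alpha\omega$. Choose $l\ge1$ such that $\sigma$ and $\alpha^l\sigma$ have no common edge. Let $\varphi\in Q_\rho(x,y)$, and view $J=J_{\varphi^{-1}U}(\sigma)$ as a path in $U$. By Lemma~\ref{lem:forcing}, it lies on the axis of $\hat\varphi(\alpha)$ and covers at most $l$ periods. So $J$ lies in one of finitely many $G$-orbits of paths. By changing the representative $\hat\varphi$, we may assume that $J$ belongs to a finite list which does not depend on $\varphi$.

For each $\gamma\in\{\alpha,b_1,\dots,b_n\}$, the intersection $\sigma\cap\gamma\sigma$ contains the $2r$-tile $\gamma\tau$. By \eqref{eq:displ} and Corollary~\ref{cor:returns}, $\hat\varphi(\gamma)$ belongs to the finite set $X(J)$. So there are finitely many possibilities for the restriction of $\hat\varphi$ to $\langle B,\alpha\rangle$. Two elements with the same restriction lie in the same left coset of $\Fix(\langle B,\alpha\rangle)$.
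\end{proof}

\subsection{Acylindrical hyperbolicity of the outer automorphism group}

It remains to check that two of these fixators have trivial intersection.

\begin{lemma}\label{lem:fixators}
Write $G=B*G_p$, where $B=G_1*\dots*G_{p-1}*\F_N$. Let $\alpha$ be loxodromic in the Bass--Serre tree $S$, and let $K=\Fix(\langle B,\alpha\rangle)$. Then $K$ embeds in $\Aut(G_p)$. Moreover, if a subgroup $R\subseteq G$ strictly contains a conjugate of $G_p$, then $K\cap\Fix(R)$ is trivial.
\end{lemma}

\begin{proof}
Let $\theta\in K$, with a representative $\hat\theta$ which is the identity on $\langle B,\alpha\rangle$. Let $v$ and $v'$ be the vertices of $S$ fixed by $B$ and by $\hat\theta(G_p)$. The Bass--Serre tree of $G=B*\hat\theta(G_p)$ maps equivariantly to $S$, with an edge going to $[v,v']$. This map is locally injective, because edge stabilisers in $S$ are trivial. By minimality, it is a homeomorphism. So $\theta$ fixes $S$. In other words, there is an automorphism $h$ of $S$ with $h(\gamma z)=\hat\theta(\gamma)h(z)$ for all $\gamma\in G$ and $z\in S$.

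This automorphism fixes $v$ and $\alpha v\neq v$. So it fixes the first edge $s$ of $[v,\alpha v]$. Let $C$ be the stabiliser of the other endpoint of $s$. It is a conjugate of $G_p$, and $G=B*C$. Thus $\hat\theta$ preserves $C$ and is determined by its restriction to $C$. Also, $\hat\theta$ is the only representative of $\theta$ which fixes $s$. This embeds $K$ in $\Aut(C)$.

Assume that $\theta$ also has a representative which is the identity on $R$. Let $w$ be the vertex fixed by the conjugate of $G_p$ contained in $R$. This representative fixes every point of the orbit $R\cdot w$, which is not reduced to $w$. So it fixes an edge at $w$, and it is the identity on the stabiliser of $w$. As $S$ has one orbit of edges, conjugating it by an inner automorphism gives a representative of $\theta$ which fixes $s$ and is the identity on $C$. This must be $\hat\theta$, so $\theta$ is trivial.
\end{proof}

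\begin{proof}[Proof of Theorem~\ref{thm:relative}]
If $p=0$, then $\m A=\Out(\F_N)$ and the statement is proved in \cite{BF14}. If $p=3$, $N=0$ and all the $G_i$ have order two, then $\mathcal A$ has finite index in $\Out(G)\simeq\mathrm{PGL}_2(\Z)$. It is then a nonelementary hyperbolic group, so all its elements of infinite order are generalised loxodromic, and Lemma~\ref{lem:existence} concludes. We exclude these two cases.

Number the factors so that $G_p$ has the smallest cardinality. Then $B=G_1*\dots*G_{p-1}*\F_N$ is neither peripheral nor virtually cyclic. By Lemma~\ref{lem:general}, the group $\Gt$ is of general type. Let $\rho$ be given by Proposition~\ref{prop:criterion} for $\Lambda=\Gt$ and $o=T$.

Apply Proposition~\ref{prop:factor} to $G=B*G_p$. We get points $x_1,y_1$ such that $Q_\rho(x_1,y_1)$ is covered by finitely many left cosets of a group $K$ as in Lemma~\ref{lem:fixators}. If $G_p$ is finite, then $K$ and $Q_\rho(x_1,y_1)$ are finite. The hypothesis of Proposition~\ref{prop:criterion} then holds with $(x_2,y_2)=(x_1,y_1)$.

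Assume that $G_p$ is infinite. Write $G=B'*C'$, where $C'$ is $G_1$ if $p\ge2$ and a cyclic free factor of $\F_N$ otherwise, and where $B'$ is the product of the remaining factors. Since $p+N\ge3$, the group $B'$ strictly contains $G_p$, and it is neither peripheral nor virtually cyclic. By Proposition~\ref{prop:factor}, there are $x_2,y_2$ such that $Q_\rho(x_2,y_2)$ is covered by finitely many left cosets of $\Fix(B')$.

Let $\psi\in\Gt$. Then $\psi Q_\rho(x_2,y_2)\psi^{-1}$ is covered by finitely many left cosets of $\Fix(\hat\psi(B'))$, and $\hat\psi(B')$ strictly contains a conjugate of $G_p$. By Lemma~\ref{lem:fixators}, each of these cosets meets each left coset of $K$ in at most one element. So the hypothesis of Proposition~\ref{prop:criterion} holds again.

In both cases, $\Gt$ contains an element which is WPD for the action of $\Gamma$ on $\FF$. It is fully irreducible by Theorem~\ref{thm:background}(3). Finally, $\mathcal A$ is not virtually cyclic, since it contains a subgroup of general type. The theorem follows.
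\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G=G_1*\dots*G_p*\F_N$ be a Grushko decomposition, so that the $G_i$ are freely indecomposable and not infinite cyclic. They are finitely generated, and $p+N\ge3$. Every automorphism permutes their conjugacy classes, so $\Out(G)=\Out(G,\calf)$ and Theorem~\ref{thm:relative} applies.
\end{proof}

\begin{remark}\label{rk:fg}
An example from \cite[Section~5.3]{GeH} can be adapted to show that finite generation is needed. Let $G$ be the free product of three free abelian groups of countably infinite rank. Then $\Gt$ is an infinite normal subgroup of $\Out(G)$. Each of its elements is a product of partial conjugations involving only finitely many basis elements. So it commutes with an infinite group of automorphisms of the factors, which meets $\Gt$ trivially. Hence no element of infinite order in $\Gt$ has a virtually cyclic centraliser in $\Out(G)$. By \cite[Lemma~7.2]{Osin}, $\Out(G)$ is not acylindrically hyperbolic.
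\end{remark}

\section{Free products: the general case}\label{sec:general}

We now drop the assumptions on $p$ and $N$. Acylindrical hyperbolicity passes to subgroups of finite index and to extensions with finite kernel. In an acylindrically hyperbolic group, an infinite normal subgroup contains two independent loxodromic elements \cite[Lemma~7.2]{Osin}, so its centraliser is finite.

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
By Theorem~\ref{thm:main}, we may assume that the Grushko decomposition of $G$ has two factors. If both are infinite cyclic, then $\Out(G)=\mathrm{GL}_2(\Z)$ is acylindrically hyperbolic. In the other two cases, $\Out(G)$ preserves a splitting with one orbit of edges, and it is described in \cite{Levitt}.

Suppose that $G=A*B$ with neither factor infinite cyclic. Then $\Out(G)$ contains $\Aut(A)\times\Aut(B)$, with index two if $A\simeq B$ and index one otherwise. If $\Out(G)$ is acylindrically hyperbolic, then one of the direct factors is finite, and the other one has finite index and is acylindrically hyperbolic. Conversely, assume that $\Aut(B)$ is finite and $\Aut(A)$ is acylindrically hyperbolic. Then $A\not\simeq B$, and $\Out(G)=\Aut(A)\times\Aut(B)$ is acylindrically hyperbolic.

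Suppose that $G=A*\langle x\rangle$, with $x$ of infinite order and $A\not\simeq\Z$. If $A$ is finite, so is $\Out(G)$. If $A$ is infinite, consider the automorphisms $x\mapsto ax$ and $x\mapsto xa$, with $a\in A$, which are the identity on $A$. They form two commuting copies of $A$ in $\Out(G)$, both normal in a subgroup of index two. So $\Out(G)$ is not acylindrically hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tf}]
By Stallings' theorem \cite{Stallings}, $G$ is a nontrivial free product. We only need to exclude the third case of Theorem~\ref{thm:classification}. If $\Aut(B)$ is finite, then the centre of $B$ has finite index, so $[B,B]$ is finite by Schur's theorem. As $B$ is finitely generated and torsion-free, $B\simeq\Z^d$ for some $d\ge1$. Finiteness of $\Aut(B)$ gives $d=1$, which is excluded.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3mfd}]
The prime decomposition induces a Grushko decomposition of $G=\pi_1(M)$. It has at least three factors, by the Poincar\'e conjecture. The homomorphism $\pi_0(\mathrm{Diff}^+(M))\to\Out(G)$ has finite kernel. Its image contains $\Out(G,\calf^{\mathrm t})$, whose generators are realised by slides, spins and interchanges of handles. For these facts, see \cite{McC} and \cite[Section~2]{HW}. By Theorem~\ref{thm:relative}, the image is acylindrically hyperbolic, and hence so is $\pi_0(\mathrm{Diff}^+(M))$.
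\end{proof}

\end{document}
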